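\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Open Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\nb}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\ov}{\overline}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{Self-similar solutions to the compressible Navier-Stokes equations for large data without symmetry}
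\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct forward self-similar and rotated self-similar weak solutions to the isentropic compressible Navier-Stokes equations in two and three dimensions. The scale invariant data are arbitrarily large and no symmetry is assumed. Every adiabatic exponent $\ga>1$ is allowed. In the plane, and in three dimensions when $\ga>3$, the singular initial density becomes locally bounded at once.
\end{abstract}

\section{Introduction}

The density $\rho\ge0$ and the velocity $v$ of a viscous isentropic gas in $\R^d$, $d\in\{2,3\}$, satisfy
\begin{equation}\label{CNS}
\begin{array}{l}
\pd_t\rho+\div(\rho v)=0\\
\pd_t(\rho v)+\div(\rho v\otimes v)+\nb\rho^\ga=\cL v
\end{array}
\quad\text{in }\R^d\times(0,\infty),
\end{equation}
with $\rho|_{t=0}=\rho_0$ and $\rho v|_{t=0}=\rho_0v_0$. Here $\ga>1$, and $\cL v=\mu\Delta v+\mu'\nb\div v$ with constants $\mu>0$ and $\mu'\ge0$.

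The system has an exact scaling symmetry, see Lei and Xin \cite{LX}. Put
\[
a=\frac2{\ga+1},\qquad b=\frac{\ga-1}{\ga+1},\qquad\text{so that}\quad a+b=1,\quad a\ga=1+b .
\]
For $\la>0$, solutions are mapped to solutions by
\begin{equation}\label{scaling}
\rho^\la(x,t)=\la^a\rho(\la x,\la^{1+b}t),\qquad v^\la(x,t)=\la^bv(\la x,\la^{1+b}t).
\end{equation}
A solution fixed by all these maps is \emph{self-similar} (SS). Its data $\rho_0$ and $v_0$ are homogeneous of degrees $-a$ and $-b$. Such data are singular at the origin, and their energy is finite locally but not globally. Formally, the limit $\ga\to\infty$ gives the incompressible scaling.

For incompressible fluids, Jia and \v Sver\'ak \cite{JS} proved that every locally H\"older continuous homogeneous datum on $\R^3\setminus\{0\}$, however large, gives rise to a self-similar solution. Korobkov and Tsai \cite{KT} treated the half space. Bradshaw and Tsai \cite{BT1,BT2} found a construction based on an energy estimate in similarity variables. It also produces discretely self-similar solutions and solutions that are self-similar up to a rotation. Recent work covers the plane \cite{AGKR,GLX1,GLX2}, higher dimensions \cite{LMZ}, and coupled systems with the incompressible scaling \cite{LT}.

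Much less is known for compressible fluids. Guo and Jiang \cite{GJ} ruled out self-similar solutions of finite energy for the one dimensional isothermal equations. Germain and Iwabuchi \cite{GI} constructed small, radially symmetric forward self-similar solutions of the heat conducting system, whose scaling differs from \eqref{scaling}. In both works the profile solves an ordinary differential equation. The theory of weak solutions of Lions \cite{Lions} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} admits large data when $\ga>d/2$. It does not yield self-similar solutions, because weak solutions are not known to be unique. To our knowledge, it has remained open whether the theorem of Jia and \v Sver\'ak has a counterpart for a compressible fluid.

The aim of this paper is to prove such a counterpart for \eqref{CNS}. We include the rotational correction of \cite{BT2}. Let $J$ be the skew-symmetric matrix generating the rotations of the $(x_1,x_2)$-plane. Fix $\alpha\in\R$ and let $Q_\la=\exp(\alpha(1+b)(\log\la)J)$. We call $(\rho,v)$ \emph{rotated self-similar} (RSS) with angular speed $\alpha$ if
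\begin{equation}\label{RSS}
\rho(x,t)=\la^a\rho(\la Q_\la x,\la^{1+b}t),\qquad
v(x,t)=\la^bQ_\la^{-1}v(\la Q_\la x,\la^{1+b}t)\qquad\forall\la>0 .
\end{equation}
The case $\alpha=0$ is SS. Data are RSS if \eqref{RSS} holds with $t$ deleted. Any pair of functions on the unit sphere has exactly one RSS extension.

Let $\beta=\frac1{1+b}=\frac{\ga+1}{2\ga}$. The choice $\la=t^{-\beta}$ shows that \eqref{RSS} is equivalent to
\begin{equation}\label{transform}
\rho=t^{-1/\ga}\vr(y),\qquad v=t^{\beta-1}e^{\alpha(\log t)J}u(y),\qquad y=t^{-\beta}e^{-\alpha(\log t)J}x .
\end{equation}
We set
\begin{equation}\label{constants}
\xi(y)=\beta y+\alpha Jy,\quad M=(\beta-1)I+\alpha J,\quad c=\beta d-\frac1\ga,\quad\kappa=\beta d-1 .
\end{equation}
Since $2\beta=1+1/\ga$ and $b\beta=1-\beta$, we have
\begin{equation}\label{kappa}
\kappa=c+2(\beta-1)=c-2b\beta>0 .
\end{equation}
Under \eqref{transform}, the system \eqref{CNS} becomes
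\begin{equation}\label{profile}
\begin{array}{l}
\div(\vr V)+c\vr=0,\qquad V:=u-\xi,\\
\div(u\otimes\vr V)+\vr(c+M)u+\nb\vr^\ga=\cL u
\end{array}
\qquad\text{in }\R^d .
\end{equation}

We measure the distance from a solution to its data by the relative energy, see \cite{FJN}. For a function $f$ write $f(z|r)=f(z)-f(r)-f'(r)(z-r)$, and let $H(z)=z^\ga/(\ga-1)$. Let $\cS$ be the set of $S\in C([0,\infty))\cap C^1((0,\infty))$ that are affine for large $z$ and satisfy $zS'(z)\to0$ as $z\to0$. The next definition adapts the energy perturbed solutions of \cite{BT2}.

\begin{definition}[EP-solutions to \eqref{CNS}]\label{def.EP}
A pair $(\rho,v)$ with $\rho\ge0$ is an \emph{EP-solution} with data $(\rho_0,v_0)$ if the following hold.
\begin{itemize}
\item $v\in L^2(0,T;H^1(B_K))$ for all $T,K>0$.
\item The quantity
\[
E(t)=\int_{\R^d}\Big(\frac12\rho|v-v_0|^2+H(\rho|\rho_0)\Big)(x,t)\,dx
\]
is bounded on bounded time intervals, and $E(t)\to0$ as $t\to0^+$.
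\item In the sense of distributions on $\R^d\times(0,\infty)$, the pair solves \eqref{CNS} and
\begin{equation}\label{renorm.t}
\pd_tS(\rho)+\div(S(\rho)v)+(\rho S'(\rho)-S(\rho))\div v=0\qquad\forall S\in\cS .
\end{equation}
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Let $d\in\{2,3\}$, $\ga>1$ and $\alpha\in\R$. Let $(\rho_0,v_0)$ be RSS with angular speed $\alpha$, with $0<\rho_0\in C^1(\R^d\setminus\{0\})$ and $v_0\in C^2(\R^d\setminus\{0\})$.

(i) (Existence) There is an EP-solution $(\rho,v)$ with these data which is RSS with the same $\alpha$. It satisfies $E(t)=E(1)\,t^\kappa$. As $t\to0^+$, $\rho\to\rho_0$ in $L^\ga_{loc}(\R^d)$ and $\rho v\to\rho_0v_0$ in $L^1_{loc}(\R^d)$.

(ii) (Regularity) If $d=2$, or if $d=3$ and $\ga>3$, then $\rho(t)\in L^\infty_{loc}(\R^d)$ and $v(t)\in W^{1,q}_{loc}(\R^d)$ for all $t>0$ and $q<\infty$.
\end{theorem}

\emph{Comments on Theorem \ref{main}}
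\begin{itemize}
\item For $\alpha=0$, every positive $C^1$ density and every $C^2$ velocity on the unit sphere generate a self-similar solution.
\item For $d=3$ the theorem includes $1<\ga\le3/2$, in particular the value $\ga=7/5$ for air. This range is not covered by \cite{Lions,FNP}. Jiang and Zhang \cite{JZha} reached it for spherically symmetric data.
\item The solution also satisfies a relative energy inequality, stated in similarity variables as \eqref{REI}. We make no claim of uniqueness.
\end{itemize}

The starting point of the proof is the idea of \cite{BT1,BT2}. In similarity variables, the scaling terms contribute a positive multiple of the energy and the rotation terms contribute nothing. One subtracts a profile that agrees with the data at infinity but has had its core removed. The quadratic terms created by this profile are then small, and Brouwer's theorem gives Galerkin approximations. For \eqref{profile}, the kinetic and internal energies both appear with the coefficient $\kappa$, so the idea can be applied to the relative energy.

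Three further difficulties come from compressibility. First, by \eqref{profile} mass is absorbed at the rate $c$ and has to be supplied from infinity. On a bounded domain we cut off $\xi$ and inject the missing mass, in a way that preserves the coercivity. Second, for $d=3$ and small $\ga$, the energy does not prevent $\vr|u|^2$ from concentrating. Since \eqref{profile} is stationary, we can use the weighted pressure estimates developed for steady flows in \cite{FGS,PS,JZho,PW}. Third, we need strong convergence of the density. The method of Lions \cite{Lions} and Feireisl \cite{F} gives a transport inequality for the oscillations. Here there is no initial time at which they are known to vanish, and the mass is infinite. We show that the relative energy keeps oscillations from entering at infinity.

\medskip\noindent\emph{Notation.}\quad $B_K$ is the ball of radius $K$ centered at $0$. We use the convention $(\div(u\otimes m))_i=\pd_j(u_im_j)$ and write $\nu=\mu+\mu'$. Constants may depend on $d,\ga,\mu,\mu',\alpha$ and the data. A bar denotes a weak limit in $L^1_{loc}$.

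\medskip\noindent\emph{Organization.}\quad Section 2 sets up the problem for the profile and builds approximate solutions. Section 3 proves their compactness and the regularity of the limit. Theorem \ref{main} is deduced in Section 4. The Appendix records two questions that we leave open.

\section{The stationary problem in similarity variables}\label{sec2}

From now on $(\rho_0,v_0)$ is as in Theorem \ref{main}. Differentiating \eqref{RSS} at $\la=1$ gives
\begin{equation}\label{data}
\xi\cdot\nb\rho_0+\rho_0/\ga=0,\qquad\xi\cdot\nb v_0=Mv_0 .
\end{equation}
Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=0$ on $B_{1/2}$ and $\chi=1$ outside $B_1$. For $R\ge1$, to be chosen in Lemma \ref{lem.profile}, define
\[
r=\chi(y/R)\rho_0+(1-\chi(y/R))R^{-a},\qquad W=\chi(y/R)v_0 .
\]
Write $\jy=R+|y|$ and $\Theta=\jy^{-1-b}$. By \eqref{RSS}, with constants independent of $R$,
\begin{equation}\label{rW}
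r\approx\jy^{-a},\quad r^\ga\approx\Theta,\quad|\nb r|\lec\jy^{-a-1},\quad|\nb^kW|\lec\jy^{-b-k}\quad(k\le2).
\end{equation}

We will work both on $\R^d$ and on the balls $\Omega_L=B_{4L}$, $L\ge R$. Let $\theta(y)=\theta_0(|y|/L)$, where $\theta_0$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $W_L=\theta(y/2)W$. Then $W_L=W$ on the support of $\theta$, and $W_L$ obeys the bounds for $W$ in \eqref{rW} uniformly in $L$. The value $L=\infty$ stands for $\Omega_L=\R^d$ and $\theta=1$. The errors made by $(r,W_L)$ are
\begin{align*}
g_L&=\div(rW_L)-\theta(\xi\cdot\nb r+r/\ga),\\
F_L&=W_L\cdot\nb W_L+\nb H'(r)+\theta(MW-\xi\cdot\nb W).
\end{align*}
For $\vr\ge0$ and a vector field $w$ on $\Omega_L$ we define
\begin{align*}
\cE&=\int\Big(\frac12\vr|w|^2+H(\vr|r)\Big),\qquad
\cD=\int\big(\mu|\nb w|^2+\mu'(\div w)^2\big),\\
\cQ&=\int\big(\vr(w\cdot\nb W_L)\cdot w+(\ga-1)H(\vr|r)\div W_L\big),\\
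\cR&=\int\big(\vr w\cdot F_L+(\vr-r)H''(r)g_L-w\cdot\cL W_L\big).
\end{align*}
If $d=2$, the last term of $\cR$ is understood in the weak form $\mu\nb w:\nb W_L+\mu'\div w\div W_L$. We call $w$ \emph{admissible} if $w\in H^1_0(\Omega_L)$ for $L<\infty$. For $L=\infty$ we require $\nb w\in L^2$, and also $w/|y|\in L^2$ if $d=3$.

\begin{definition}[Weak solutions to \eqref{profile}]\label{def.profile}
A pair $\vr\ge0$, $u\in H^1_{loc}(\R^d)$ is a weak solution to \eqref{profile} if $w=u-W$ is admissible and $\cE<\infty$ for $L=\infty$, if \eqref{profile} and
\begin{equation}\label{renorm}
\div(S(\vr)V)+cS(\vr)+(\vr S'(\vr)-S(\vr))(\div u-1/\ga)=0\qquad\forall S\in\cS
\end{equation}
hold in the sense of distributions, and if
\begin{equation}\label{REI}
\kappa\cE+\cD+\cQ+\cR\le0 .
\end{equation}
\end{definition}

This section and the next are devoted to the following result.

\begin{theorem}[Existence of weak solutions to \eqref{profile}]\label{thm.profile}
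Let $R$ be as in Lemma \ref{lem.profile}. Then \eqref{profile} has a weak solution, and $\vr^\ga+\vr|u|^2\in L^s_{loc}$ for some $s>1$.
\end{theorem}

\begin{lemma}[Estimates for the revised profile]\label{lem.profile}
Let $\kappa'=\beta d-2/\ga$, which is positive. There are $R\ge1$ and $\vartheta<1$ such that the following hold uniformly in $L\in[R,\infty]$, for $\vr\ge0$ and admissible $w$.
\begin{enumerate}
\item We have $|\div W_L|\le\kappa'$, and the integrand of $\cQ$ is bounded in modulus by $\kappa/2$ times that of $\cE$.
\item The contribution of $\{|y|>K\}$ to $\cR$ is bounded by $C_K(1+\cE+\cD)^{(1+\vartheta)/2}$, where $C_0<\infty$ and $C_K\to0$ as $K\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\kappa'\ge2\beta-2/\ga=1-1/\ga>0$. Since $|\nb W_L|\lec R^{-1-b}$, part 1 holds for large $R$. We fix such an $R$, and constants may now depend on it.

By \eqref{data}, the terms multiplied by $\theta$ in $g_L$ and $F_L$ vanish outside $B_R$. Hence \eqref{rW}, $a+b=1$ and $a(\ga-1)=2b$ give
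\begin{equation}\label{errors}
|g_L|\lec r\Theta,\qquad r|F_L|^2+r^{-1}|\cL W_L|^2\lec\Theta^3,\qquad|y||\cL W_L|\lec\Theta .
\end{equation}
Note that $\Theta\le1$, and that $\Theta^3\in L^1(\R^d)$ because $b>0$.

Put $z=\vr/r$, so that $H(\vr|r)=r^\ga H(z|1)$. The function $H(z|1)$ is comparable to $(z-1)^2$ for $z\le2$ and to $z^\ga$ for $z\ge2$. With $\vartheta=\max(1/2,1/\ga)$ it follows that
\[
|z-1|\Theta^2\lec H(\vr|r)^{1/2}\Theta^{3/2}+H(\vr|r)^\vartheta\Theta^{2-\vartheta}.
\]
As $(2-\vartheta)/(1-\vartheta)\ge3$, H\"older's inequality gives
\[
I_K:=\int_{|y|>K}\big(\Theta^3+|z-1|\Theta^2\big)\le C_K(1+\cE)^\vartheta,
\]
with $C_K$ as in the statement. All the remaining integrals are over $\{|y|>K\}$. By \eqref{errors},
\[
\int|\vr-r|H''(r)|g_L|\lec I_K,\qquad
\int\vr|w||F_L|\lec\cE^{1/2}\Big(\int z\Theta^3\Big)^{1/2}\lec\cE^{1/2}I_K^{1/2}.
\]
If $d=2$, then $\Theta\in L^2$, and the viscous term is at most $C\cD^{1/2}\|\Theta\|_{L^2(|y|>K)}$. If $d=3$, we separate the sets $\{z\ge1/2\}$ and $\{z<1/2\}$ and use Hardy's inequality on the second:
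\[
\int|w||\cL W_L|\lec\cE^{1/2}\Big(\int\Theta^3\Big)^{1/2}+\cD^{1/2}\Big(\int_{z<1/2}\Theta^2\Big)^{1/2}\lec(\cE+\cD)^{1/2}I_K^{1/2}.\qedhere
\]
\end{proof}

We now describe the approximate problem on $\Omega_L$, $L<\infty$. Define the mass source
\[
h=r\big((1-\theta)c-\xi\cdot\nb\theta\big).
\]
It is nonnegative and vanishes in $B_L$. Since $\div\xi=\beta d\ge c$, we have, with $Y=W_L-\theta\xi$,
\begin{equation}\label{h}
\div(rY)+cr-h=g_L,\qquad\div(\theta\xi)\le\beta d-h/r .
\end{equation}
For $0<\delta\le1$ let $\e=\delta^2$, $p_\delta(z)=z^\ga+\delta z^2$ and $H_\delta(z)=H(z)+\delta z^2$. We look for $\vr$ and $w\in H^1_0(\Omega_L)$ such that, with $u=W_L+w$ and $m=\vr(Y+w)-\e\nb\vr$,
\begin{align}
&\div m+c\vr=h,\qquad m\cdot n|_{\pd\Omega_L}=0,\label{app1}\\
&\div(u\otimes m)+\vr(c+M)u+\nb p_\delta(\vr)=\cL u+hW_L+(1-\theta)\vr MW_L .\label{app2}
\end{align}
The artificial diffusion and pressure are of the kind used in \cite{FNP,NS}.

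\begin{lemma}[Approximate solutions]\label{lem.app}
For each large $L$ there is $\delta\le1/L$ for which \eqref{app1}--\eqref{app2} has a weak solution with $0\le\vr\in H^1(\Omega_L)$ and $\vr^{\ga/2}\in H^1(\Omega_L)$. It satisfies
\begin{gather}
\cE+\cD+\e\int\big(\delta|\nb\vr|^2+|\nb\vr^{\ga/2}|^2\big)\le C,\label{uniform}\\
\kappa\cE+\cD+\cQ+\cR\le C/L,\label{REI.app}
\end{gather}
where $C$ does not depend on $L$.
\end{lemma}

\begin{proof}
Let $X_k\subset C_c^\infty(\Omega_L;\R^d)$ be increasing finite dimensional spaces whose union is dense in $C_c^\infty$ for the $C^1$ norm. For $w\in X_k$, the field $Y+w$ vanishes on $\pd\Omega_L$, and \eqref{app1} is a linear Neumann problem for $\vr$. Its adjoint $-\e\Delta-(Y+w)\cdot\nb+c$ obeys the maximum principle. Hence there is a unique solution, and it is nonnegative. It lies in $W^{2,q}$ for all $q<\infty$ and depends continuously on $w$. By the strong maximum principle and Hopf's lemma, $\vr>0$ on $\ov\Omega_L$.

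In view of \eqref{app1}, equation \eqref{app2} reads $P(w)=0$, where
\[
P(w)=m\cdot\nb u+hw+\vr Mw+\theta\vr MW_L+\nb p_\delta(\vr)-\cL u .
\]
We estimate $\int P(w)\cdot w$ from below. By \eqref{app1}, $Jw\cdot w=0$ and \eqref{kappa},
\begin{equation}\label{kinetic}
\int(m\cdot\nb w+hw+\vr Mw)\cdot w=\frac12\int(\kappa\vr+h)|w|^2 .
\end{equation}

For the pressure, we test \eqref{app1} with $\zeta=H_\delta'(\vr)-H_\delta'(r)$ and use $p_\delta'(z)=zH_\delta''(z)$. This gives
\[
\int\nb p_\delta(\vr)\cdot w=\int\big(\vr w\cdot\nb H_\delta'(r)+\e\nb\vr\cdot\nb\zeta\big)+A,
\]
where
\[
A=\int\big(p_\delta(\vr)\div Y+\vr Y\cdot\nb H_\delta'(r)+(c\vr-h)\zeta\big).
\]
We subtract $\int\div(p_\delta(r)Y)=0$ from $A$ and then use the identity in \eqref{h}:
\begin{align*}
A&=\int\big(p_\delta(\vr|r)\div Y+(\vr-r)H_\delta''(r)\div(rY)+(c\vr-h)\zeta\big)\\
&=\int\big(p_\delta(\vr|r)\div W_L+(\vr-r)H_\delta''(r)g_L+N\big),
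\end{align*}
with
\[
N=-p_\delta(\vr|r)\div(\theta\xi)+c\big(\vr\zeta-(\vr-r)rH_\delta''(r)\big)-h\,(H_\delta')(\vr|r).
\]
The expression $N$ is linear in $H_\delta$, which is a positive combination of the powers $f(z)=z^j$ with $j\in\{\ga,2\}$. The pressure belonging to $f$ is $(j-1)f$, and the contribution of $f$ to $N$ equals
\[
\big(jc-(j-1)\div(\theta\xi)\big)f(\vr|r)-h\,(f')(\vr|r).
\]
Young's inequality $jz^{j-1}\le(j-1)z^j+1$ is equivalent to $r(f')(\vr|r)\le(j-1)f(\vr|r)$. Together with the inequality in \eqref{h}, it shows that this contribution is at least
\[
\big(jc-(j-1)\beta d\big)f(\vr|r)=(\beta d-j/\ga)f(\vr|r).
\]
Therefore
\begin{equation}\label{internal}
N\ge\kappa H(\vr|r)+\delta\kappa'(\vr-r)^2 .
\end{equation}

We add the remaining terms $\int(m\cdot\nb W_L+\theta\vr MW_L-\cL u)\cdot w$. Using \eqref{kinetic}, \eqref{internal} and $|\div W_L|\le\kappa'$, we obtain
\begin{align*}
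\int P(w)\cdot w\ge{}&\kappa\cE+\cD+\cQ+\cR+\e\int H_\delta''(\vr)|\nb\vr|^2\\
&+2\delta\int\big(\vr w\cdot\nb r+(\vr-r)g_L\big)
-\e\int\big((\nb\vr\cdot\nb W_L)\cdot w+\nb\vr\cdot\nb H_\delta'(r)\big).
\end{align*}
Since $\e/\delta=\delta$, the second line is bounded in modulus by $\e\delta\|\nb\vr\|_2^2+C(L)\delta(1+\cE+\cD)$. We choose $\delta\le1/L$ with $C(L)\delta\le1/L$. As $H_\delta''=2\delta+\ga\vr^{\ga-2}$,
\begin{equation}\label{coercive}
\int P(w)\cdot w\ge\kappa\cE+\cD+\cQ+\cR+\e\int(\delta+\vr^{\ga-2})|\nb\vr|^2-\frac{1+\cE+\cD}L .
\end{equation}
By Lemma \ref{lem.profile}, for large $L$ the right side is at least
\[
\frac\kappa4\cE+\frac12\cD+\e\int(\delta+\vr^{\ga-2})|\nb\vr|^2-C,
\]
with $C$ independent of $k$ and $L$. Thus $\int P(w)\cdot w>0$ on a large sphere in $X_k$. Brouwer's theorem gives $w_k\in X_k$ with $P(w_k)$ orthogonal to $X_k$. By \eqref{coercive}, $w_k$ and its density $\vr_k$ satisfy \eqref{uniform} and \eqref{REI.app}.

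Now let $k\to\infty$ with $L$ fixed. The functions $w_k$, $\vr_k$ and $\vr_k^{\ga/2}$ are bounded in $H^1$. A subsequence therefore converges weakly in $H^1$ and strongly in $L^q$ for $q<6$. This suffices to pass to the limit in \eqref{app1}, \eqref{app2}, $\cE$, $\cQ$ and $\cR$. The gradient terms are weakly lower semicontinuous, so \eqref{uniform} and \eqref{REI.app} persist.
\end{proof}

\section{Compactness and regularity}\label{sec3}

Let $(\vr_n,u_n)$ be the solutions of Lemma \ref{lem.app} for a sequence $L_n\to\infty$. We drop the index from $\delta$ and $\e$ and pass to subsequences without comment. Put $V_n=u_n-\xi$ and $p_n=p_\delta(\vr_n)$. Note that $p_n\in L^3$ for each $n$. By \eqref{uniform},
\begin{equation}\label{eps}
\e\|\nb\vr_n\|_2\lec\delta^{1/2}\to0 .
\end{equation}
In $B_{L_n}$ we have $m_n=\vr_nV_n-\e\nb\vr_n$ and $\div m_n=-c\vr_n$. Subtracting $\div(\xi\otimes m_n)$ from \eqref{app2}, we find there
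\begin{equation}\label{momentum}
\div(\vr_nV_n\otimes V_n)+\nb p_n=\cL u_n+\e\div(V_n\otimes\nb\vr_n)+f_n,
\end{equation}
where $f_n=-(\beta+\alpha J)m_n-c\vr_nV_n-\vr_nMu_n$.

\begin{lemma}[Local bounds]\label{lem.bounds}
The sequence $u_n$ is bounded in $H^1_{loc}$. For some $s>1$, the sequences $\vr_n(1+|u_n|^2)$ and $p_n$ are bounded in $L^s_{loc}$. Moreover $\delta\vr_n^2\to0$ in $L^1_{loc}$.
\end{lemma}

\begin{proof}
By \eqref{uniform}, $\int_{\{\vr_n<r/2\}}r^\ga\le C$. On the other hand $r^\ga\notin L^1(\R^d)$, since $1+b<d$. Thus $\vr_n\ge r/2$ on a subset of a fixed large ball whose measure is bounded below. The bounds on $\cE$ and $\cD$ and Poincar\'e's inequality now bound $u_n$ in $H^1_{loc}$. Also $\vr_n^\ga$, $\vr_n|V_n|^2$ and $f_n$ are bounded in $L^1_{loc}$. The right side of \eqref{momentum} has the form $\div A_n+f_n$, with $A_n$ bounded in $L^{3/2}_{loc}$ by \eqref{eps}.

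We next bound $p_n$ in $L^1_{loc}$. Let $\phi$ be a standard mollifier. By \eqref{momentum}, $\Delta p_n$ is a sum of derivatives of order at most two of functions bounded in $L^1_{loc}$. By the weak type Calder\'on-Zygmund estimate, on any ball $p_n=p_n'+p_n''$, where $p_n'$ is bounded in weak $L^1$ and $p_n''$ is harmonic. Here $p_n'$ is the Newtonian potential of the localized right side, so $\phi*p_n'$ is bounded in $C^1$. By \eqref{momentum}, $\nb\phi*p_n$ is locally bounded too. Since $\phi$ is radial, $\nb p_n''=\nb\phi*p_n''$ is bounded on smaller balls. Thus $p_n''$ has bounded oscillation there. Both $p_n$ and $p_n'$ are bounded on a large part of the ball, by Chebyshev's inequality, so $p_n''$ is bounded. We conclude that
\begin{equation}\label{CZ}
p_n=p_n'+O(1)\quad\text{locally}.
\end{equation}
It remains to replace weak $L^1$ by $L^1$, and we use the sign of $p_n$ for this. Let $\eta\ge0$ be a test function. Integrating by parts, $\int\eta p_n'$ is bounded, because the second derivatives of the Newtonian potential of $\eta$ are bounded. By \eqref{CZ}, $\int\eta p_n\le C$.

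We turn to $\vr_n|u_n|^2$. If $d=2$, then $u_n$ is bounded in $L^q_{loc}$ for all $q<\infty$, and any $s<\ga$ will do. Let $d=3$. We use a weighted test function as in \cite{FGS,PS}. For $0<\sigma<1$, $0<\tau\le1$ and $y_0$ in a fixed ball $B_K$, put
\[
\Lambda=(|y-y_0|^2+\tau^2)^{-\sigma/2},\qquad X=(y-y_0)\Lambda .
\]
The matrix $\nb X$ is symmetric, with eigenvalues between $(1-\sigma)\Lambda$ and $\Lambda$. Uniformly in $y_0$ and $\tau$, $X$ is bounded in $L^\infty_{loc}$ and $\Lambda$ in $L^3_{loc}$. We test \eqref{momentum} with $\eta X$, where $\eta\ge0$ equals $1$ on $B_{K+1}$. The term $\eta\vr_nV_n\otimes V_n:\nb X$ is nonnegative, so $\int\eta p_n\Lambda\le C$. Hence $\int_{B_\tau(y_0)}\vr_n^\ga\lec\tau^\sigma$.

Fix $s$ with $1<s<3\ga/(\ga+2)$, which implies $s<\ga$. If $\sigma$ is close to $1$, H\"older's inequality gives
\[
\int_{B_\tau(y_0)}\vr_n^s\lec\tau^{3-(3-\sigma)s/\ga}\le\tau^s .
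\]
Adams' trace inequality \cite{Adams} says that if $s>1$ and a measure $\omega$ on $\R^3$ satisfies $\omega(B_\tau(y_0))\le C_1\tau^s$ for all balls, then $\int|\varphi|^{2s}d\omega\le C(s)C_1\|\nb\varphi\|_2^{2s}$ for $\varphi\in H^1(\R^3)$. We apply it to $d\omega=\vr_n^s1_{B_{K-1}}dy$ and $\varphi=\eta u_n$. This bounds $\vr_n|u_n|^2$ in $L^s_{loc}$.

In both dimensions we may assume $s\le3/2$. Then $\vr_nV_n\otimes V_n$, $A_n$ and $f_n$ are bounded in $L^s_{loc}$. By the Calder\'on-Zygmund inequality and \eqref{CZ}, so is $p_n$. Finally, $\delta\vr_n^2$ tends to zero in measure and is bounded in $L^s_{loc}$. Hence it tends to zero in $L^1_{loc}$.
\end{proof}

We may now assume that $\vr_n\rightharpoonup\vr$ in $L^\ga_{loc}$, and that $u_n\to u$ weakly in $H^1_{loc}$ and almost everywhere. Let $V=u-\xi$ and $w=u-W$. Then $w$ is admissible for $L=\infty$. Egorov's theorem gives the following rule.
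\begin{equation}\label{rule}
\text{If }Z_n\rightharpoonup Z\text{ in }L^1_{loc}\text{ and }Z_nV_n\text{ is bounded in }L^q_{loc},\ q>1,\text{ then }Z_nV_n\rightharpoonup ZV .
\end{equation}
In particular $\div(\vr V)+c\vr=0$.

The next two lemmas adapt arguments of Lions \cite{Lions} and Feireisl \cite{F}. Let $T$ be smooth and concave, with $T(z)=z$ on $[0,1]$ and $T(z)=2$ for $z\ge3$. For $k\in\mathbb N$ put $T_k(z)=kT(z/k)$ and $\tau_k=\ov{T_k(\vr)}$.

\begin{lemma}[Effective viscous flux]\label{lem.flux}
We have $\ov{T_k(\vr)\div u}\ge\tau_k\div u$. For every ball $B$,
\begin{equation}\label{osc}
\sup_k\limsup_{n\to\infty}\|T_k(\vr_n)-T_k(\vr)\|_{L^{\ga+1}(B)}<\infty .
\end{equation}
Moreover $T_k(\vr)-\tau_k\to0$ in $L^2_{loc}$ as $k\to\infty$.
\end{lemma}

\begin{proof}
For $\eta\in C_c^\infty$ let $\varphi_n=\nb\Delta^{-1}\big(\eta(T_k(\vr_n)-\tau_k)\big)$. Then $\varphi_n\to0$ locally uniformly, and $\nb\varphi_n$ is bounded in $L^q$ for $1<q<\infty$. We test \eqref{momentum} with $\eta\varphi_n$. The terms in which $\varphi_n$ is not differentiated tend to zero. So does the term containing $\e$, by \eqref{eps}.

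What is left of the convective term is $\int\eta V_n\cdot Z_n$, where
\[
Z_n=\vr_nV_n\cdot\nb\varphi_n=\div(\varphi_n\otimes m_n)+c\vr_n\varphi_n+\e\nb\vr_n\cdot\nb\varphi_n .
\]
Thus $Z_n\to0$ in the sense of distributions. By Lemma \ref{lem.bounds}, $Z_n$ and $|V_n||Z_n|$ are bounded in $L^q_{loc}$ for $q<s$. By \eqref{rule}, the convective term tends to zero. Since $\nb\varphi_n$ is symmetric, two integrations by parts give
\[
\int\eta\nb u_n:\nb\varphi_n=\int\eta\div u_n\div\varphi_n+o(1).
\]
We conclude that $\int\eta^2(p_n-\nu\div u_n)(T_k(\vr_n)-\tau_k)\to0$, that is,
\[
\ov{\vr^\ga T_k(\vr)}-\ov{\vr^\ga}\,\tau_k=\nu\big(\ov{T_k(\vr)\div u}-\tau_k\div u\big).
\]

The weak limit of $(\vr_n^\ga-\vr^\ga)(T_k(\vr_n)-T_k(\vr))$ is the left side plus $(\ov{\vr^\ga}-\vr^\ga)(\tau_k-T_k(\vr))$. The latter product is nonpositive by convexity. Also $(z^\ga-\tilde z^\ga)(T_k(z)-T_k(\tilde z))\ge|T_k(z)-T_k(\tilde z)|^{\ga+1}$. This proves the first claim, and it gives
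\begin{align*}
\limsup_n\int\eta^2|T_k(\vr_n)-T_k(\vr)|^{\ga+1}
&\le\nu\lim_n\int\eta^2(\div u_n-\div u)(T_k(\vr_n)-T_k(\vr))\\
&\le C\limsup_n\|\eta(T_k(\vr_n)-T_k(\vr))\|_2 .
\end{align*}
Since $\ga+1>2$, \eqref{osc} follows. Finally, $\|\tau_k-\vr\|_{L^1(B)}+\|T_k(\vr)-\vr\|_{L^1(B)}\lec k^{1-\ga}$, and $T_k(\vr)-\tau_k$ is bounded in $L^{\ga+1}(B)$ by \eqref{osc}. Interpolation gives the last claim.
\end{proof}

Let $S\in C^2([0,\infty))$ be affine for large $z$. Testing \eqref{app1} with $S'(\vr_n)$ times a smooth function gives, in $B_{L_n}$,
\begin{multline}\label{renorm.n}
\div(S(\vr_n)V_n)+cS(\vr_n)+(\vr_nS'(\vr_n)-S(\vr_n))(\div u_n-1/\ga)\\
=\e\Delta S(\vr_n)-\e S''(\vr_n)|\nb\vr_n|^2 .
\end{multline}

\begin{lemma}[Renormalization]\label{lem.renorm}
The limit $(\vr,u)$ satisfies \eqref{renorm}.
\end{lemma}

\begin{proof}
We take $S=T_k$ in \eqref{renorm.n}. Since $|T_k''(\vr_n)||\nb\vr_n|^2\lec k^{1-\ga}|\nb\vr_n^{\ga/2}|^2$, the bound \eqref{uniform} yields
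\[
\div(\tau_kV)+c\tau_k+e_k=\omega_k,\qquad e_k=\ov{(\vr T_k'(\vr)-T_k(\vr))(\div u-1/\ga)},
\]
where $\omega_k$ is a measure of total mass $O(k^{1-\ga})$.

Let $S\in C^1([0,\infty))$ with $S'=0$ on $[z_0,\infty)$. We mollify this equation and multiply by $S'$ of the mollified $\tau_k$. Since $\tau_k\in L^\infty$ and $V\in H^1_{loc}$, the commutator between the mollifier and $\div(\,\cdot\,V)$ tends to zero in $L^1_{loc}$, by \cite[Lemma II.1]{DL}. Hence the left side of \eqref{renorm}, with $\tau_k$ in place of $\vr$, equals $-S'(\tau_k)e_k$ plus a measure of total variation $O(k^{1-\ga})$.

Let $B$ be a ball and $U_k=B\cap\{\tau_k\le z_0\}$. Since $|zT_k'-T_k|\le T_k(z)1_{z\ge k}$,
\[
\|e_k\|_{L^1(U_k)}\lec\limsup_n\|T_k(\vr_n)1_{\vr_n\ge k}\|_{L^2(U_k)} .
\]
The function on the right has $L^1(B)$ norm $O(k^{1-\ga})$. On $U_k$ it is at most $z_0+|T_k(\vr_n)-\tau_k|$. By \eqref{osc}, the upper limit of its $L^{\ga+1}(U_k)$ norm is bounded uniformly in $k$. By interpolation, $S'(\tau_k)e_k\to0$ in $L^1(B)$. As $\tau_k\to\vr$ in $L^1_{loc}$, we obtain \eqref{renorm} for this $S$.

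We already know \eqref{renorm} for $S(z)=z$. A general $S\in\cS$ is reached by applying these two cases to $S(\cdot+\tau)$ and letting $\tau\to0^+$.
\end{proof}

We now exclude oscillations coming from infinity.

\begin{lemma}[Strong convergence of the density]\label{lem.strong}
Along a subsequence, $\vr_n\to\vr$ almost everywhere.
\end{lemma}

\begin{proof}
Let $D=\ov{\vr\log\vr}-\vr\log\vr\ge0$. By strict convexity it is enough to show $D=0$. We first claim that
\begin{equation}\label{D.weights}
\int D\jy^{-2b}+\int D|u|\jy^{-b}<\infty .
\end{equation}
For $z\ge0$ we have $0\le z\log z-z+1\lec H(z|1)$ and $z\log^2z\lec H(z|1)$. Put $z_n=\vr_n/r$ and $z=\vr/r$, and recall that $r^{1-\ga}\approx\jy^{2b}$. Terms affine in the density do not affect $D$. Thus $D$ is at most the weak limit of
\[
r(z_n\log z_n-z_n+1)\lec\jy^{2b}H(\vr_n|r),
\]
which bounds the first integral. Likewise $D\le\ov{\vr|\log z|}+\vr|\log z|$. With $w_n=u_n-W_{L_n}$,
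\[
\jy^{-b}\vr_n|\log z_n||w_n|\lec\vr_n|w_n|^2+H(\vr_n|r).
\]
The same inequality holds for $(\vr,w)$. Since $w_n\to w$ almost everywhere, Egorov's theorem, convexity and \eqref{uniform} show that $\cE<\infty$ for the limit and that $\int D|w|\jy^{-b}<\infty$. As $|W|\lec\jy^{-b}$, \eqref{D.weights} follows.

Next let $S_k(z)=z\int_1^zT_k(\sigma)\sigma^{-2}d\sigma$. Then $S_k\in\cS$, $zS_k'-S_k=T_k$, and $S_k(z)=z\log z$ for $z\le k$. Both $S_k$ and $z\log z-S_k$ are convex. Hence $D_k=\ov{S_k(\vr)}-S_k(\vr)$ satisfies $0\le D_k\le D$, and $D_k\to D$ in $L^1_{loc}$. We use \eqref{renorm.n} for $S_k(\cdot+\tau)$, discard the last term, and let $\tau\to0^+$ and then $n\to\infty$. Subtracting \eqref{renorm} for $S_k$ and using Lemma \ref{lem.flux}, we get
\[
\div(D_kV)+cD_k\le(T_k(\vr)-\tau_k)(\div u-1/\ga).
\]
The right side tends to zero in $L^1_{loc}$, and $D|V|\in L^1_{loc}$ by \eqref{D.weights}. Therefore
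\begin{equation}\label{D.ineq}
\div(DV)+cD\le0\qquad\text{in }\R^d .
\end{equation}

We test \eqref{D.ineq} with $\phi_K=(1+|y|^2/K^2)^{-b}$, $K\ge R$. This is allowed: cutting off $\phi_K$ at radius $\ell$ causes an error of at most $C\int_{\ell<|y|<2\ell}D\phi_K(1+|u|/\ell)$, which tends to zero by \eqref{D.weights}. Since $\phi_K$ is radial, $-\xi\cdot\nb\phi_K\le2b\beta\phi_K$. Also $|\nb\phi_K|\lec(K+|y|)^{-1}\le K^{b-1}\jy^{-b}$. By \eqref{kappa},
\[
\kappa\int D\phi_K\le\int D|u||\nb\phi_K|\lec K^{b-1}\int D|u|\jy^{-b}.
\]
As $b<1$ and $\phi_K\nearrow1$, letting $K\to\infty$ gives $D=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.profile}]
By Lemmas \ref{lem.bounds} and \ref{lem.strong}, $p_n\to\vr^\ga$, $\vr_nu_n\to\vr u$ and $\vr_nu_n\otimes V_n\to\vr u\otimes V$ in $L^1_{loc}$, and the limits lie in $L^s_{loc}$. With \eqref{eps}, this lets us pass from \eqref{app1}--\eqref{app2} to \eqref{profile}. Lemma \ref{lem.renorm} gives \eqref{renorm}.

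It remains to take the limit in \eqref{REI.app}. By part 1 of Lemma \ref{lem.profile}, the integrand of $\kappa\cE+\cQ$ is nonnegative, so Fatou's lemma applies to it. The term $\cD$ is weakly lower semicontinuous. The part of $\cR$ over any fixed ball converges, and its tails are uniformly small by part 2 of Lemma \ref{lem.profile}. This proves \eqref{REI}.
\end{proof}

The last lemma follows the bootstrap used by Lions for steady flows \cite[Chapter 6]{Lions}.

\begin{lemma}[Regularity]\label{lem.reg}
Suppose $d=2$, or $d=3$ and $\ga>3$. Then the solution of Theorem \ref{thm.profile} satisfies $\vr\in L^\infty_{loc}$ and $u\in W^{1,q}_{loc}$ for all $q<\infty$.
\end{lemma}

\begin{proof}
All spaces in this proof are local. Let $G=\nu\div u-\vr^\ga$. The limit of \eqref{momentum} gives
\begin{equation}\label{G}
\Delta G=\div\Phi,\qquad\mu\Delta\curl u=\curl\Phi,\qquad\Phi=\div(\vr V\otimes V)-f,
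\end{equation}
where $|f|\lec\vr(1+|u|)$ locally. Let $q_*>1$ be the supremum of those $q$ for which $\vr(1+|u|^2)\in L^q$. Fix $1<q<q_*$. By \eqref{G}, $G$ and $\curl u$ belong to $L^q$.

Suppose $\vr^\ga\in L^j$ with $1\le j<q$. Put $l=\ga j(1-1/q)$, so that $\vr^l\in L^{q/(q-1)}$. The function $S(z)=z\int_1^zT_k(\sigma)^l\sigma^{-2}d\sigma$ lies in $\cS$, and $|S(z)|\lec1+z^{1+l}$ uniformly in $k$. For this $S$, \eqref{renorm} reads
\[
\nu^{-1}T_k(\vr)^l\vr^\ga=-\div(S(\vr)V)-cS(\vr)-T_k(\vr)^l(G/\nu-1/\ga).
\]
By H\"older's inequality, the right side applied to a test function is bounded uniformly in $k$. Thus $\vr^\ga\in L^{1+j(1-1/q)}$. The iterates of $j\mapsto1+j(1-1/q)$ converge to $q$. Hence $\vr^\ga$, and with it $\div u$ and $\nb u$, lie in $L^j$ for all $j<q_*$.

Assume $q_*<\infty$. If $d=2$, then $\vr(1+|u|^2)\in L^q$ for all $q<\ga q_*$, a contradiction. If $d=3$, put $\bar q=\max(q_*,2)$. Sobolev's embedding gives
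\[
\frac1{q_*}\le\frac1{\ga q_*}+2\Big(\frac1{\bar q}-\frac13\Big)_+\le\frac1{\ga q_*}+\frac2{3q_*},
\]
which is impossible for $\ga>3$. So $\vr$ and $\nb u$ belong to every $L^q$, $q<\infty$.

Now $\Phi=\vr V\cdot\nb V-c\vr V-f$ lies in every $L^q$ as well. By \eqref{G}, $G$ is locally bounded, and so is $V$. Also \eqref{renorm} extends by truncation to $S(z)=z^l$, $l\ge2$. We test it with $\eta^l$, where $0\le\eta\le1$ is a cutoff, and divide by $l-1$. This gives
\[
\int(\eta\vr)^{l-1+\ga}\vr\le\int(\eta\vr)^l\vr^\ga\le C\int(\eta\vr)^{l-1}\vr,
\]
with $C$ independent of $l$. Iterating in $l$ shows $\eta\vr\le C^{1/\ga}$ almost everywhere.
\end{proof}

\section{EP-solutions to the compressible equations}\label{sec4}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(\vr,u)$ be given by Theorem \ref{thm.profile}, and define $(\rho,v)$ by \eqref{transform}. This pair is RSS. The change of variables is smooth for $t>0$, with $t\pd_ty=-\xi(y)$, and it turns \eqref{profile} into \eqref{CNS}. In the same way \eqref{renorm}, applied at each time to $z\mapsto S(t^{-1/\ga}z)$, gives \eqref{renorm.t}.

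We check the integrability of $v$. Let $\tilde w$ and $\tilde W$ be the images of $w$ and $W$ under \eqref{transform}. Then
\[
\|\nb\tilde w(t)\|_2^2=t^{\kappa-1}\|\nb w\|_2^2,\qquad|\nb\tilde W(x,t)|\lec(t+|x|^{1+b})^{-1}.
\]
Since $\kappa>0$ and $|x|^{-1-b}\in L^1_{loc}$, we get $\nb v\in L^2(B_K\times(0,T))$. Poincar\'e's inequality on dyadic balls bounds the mean of $|u|^2$ over $B_\ell$ by $C\log^2(2+\ell)$ for $\ell\ge1$. Hence, for $t\le T$,
\[
\int_{B_K}|v(t)|^2\le C(K,T)\,t^{2\beta-2}\log^2(2+1/t).
\]
This is integrable in $t$ because $2\beta>1$.

Next we consider $E$. Outside $B_R$, the integrand of $E(1)$ is that of $\cE$. Inside $B_R$ it is at most
\[
C\big(\vr|u|^2+\vr^\ga+\rho_0^\ga+|v_0|^{\ga/(\ga-1)}\big).
\]
The last two terms are $O(|y|^{-1-b})$, so $E(1)<\infty$. The data are RSS, so a change of variables gives $E(t)=t^{\beta d-1}E(1)=t^\kappa E(1)$. Thus $(\rho,v)$ is an EP-solution.

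As $E(t)\to0$, we have $\rho(t)\to\rho_0$ locally in measure. The bound $\rho^\ga\lec H(\rho|\rho_0)+\rho_0^\ga$ improves this to convergence in $L^\ga_{loc}$. Since $v_0\in L^{\ga/(\ga-1)}_{loc}$,
\[
\rho v-\rho_0v_0=\rho(v-v_0)+(\rho-\rho_0)v_0\to0\quad\text{in }L^1_{loc}.
\]
This proves (i). Part (ii) follows from Lemma \ref{lem.reg}.
\end{proof}

\section{Appendix: Two open problems}

The incompressible theory \cite{BT1,BT2} also covers data that are invariant under a single scaling factor. For \eqref{CNS} this leads to a time periodic version of \eqref{profile}. Our proof of Lemma \ref{lem.bounds} relies on stationarity and does not apply to it.

\begin{problem}
Let $d=3$ and $1<\ga\le3/2$. Suppose $\rho_0>0$ and $v_0$ are smooth away from the origin and invariant under \eqref{scaling} for one $\la>1$. Is there an EP-solution with the same invariance?
\end{problem}

The positivity and regularity of the data enter through \eqref{errors}. Without them, we have no reason to expect $E(t)$ to be finite.

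\begin{problem}
Does a self-similar weak solution exist for all self-similar data of locally finite energy, including data with jumps or vacuum?
\end{problem}

\end{document}
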